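# A regularly slice Legendrian knot that is not decomposably slice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit Legendrian knot that bounds a regular Lagrangian disk in the 4-ball but has no decomposable filling. This disproves the Lagrangian slice-ribbon conjecture for Legendrian knots and answers questions of Conway–Etnyre–Tosun and Breen. We also construct decomposably slice knots that need arbitrarily many successive rounds of saddles. The obstruction comes from iterating Casals's observation that the saddles of a decomposable concordance impose closed conditions.

## 1. Introduction

Links are Legendrian links in the standard contact $\mathbb R^3\subset S^3$, and $U$ is the unknot with $tb=-1$. Fillings are embedded, exact and orientable.

A filling is *decomposable* if it is built from Legendrian isotopies, births of split copies of $U$, and saddles [EHK]. A saddle replaces two facing cusps of a front by two parallel strands; the reverse move is a *pinch*. A filling is *regular* if, after a Weinstein homotopy, the Liouville field is tangent to it [EGL]. By [CET],

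$$\text{decomposably slice}\ \Longrightarrow\ \text{regularly slice}\ \Longrightarrow\ \text{Lagrangian slice}.$$

Breen and Zupan call the converse implications the *Lagrangian slice-ribbon conjecture* [BZ]. The second converse is addressed in [P3]. The first was raised in [CET] and is Question 1.3 and Problem 1.5 of [B]. It is recorded in [BZ] as open even for a prescribed disk. Problem 1.6 of [B] asks more generally for a proof that regularly fillable links are decomposably fillable.

**Previous results.**

- Breen proved that if $\Lambda$ is regularly slice, there is a decomposable concordance from the once-stabilized unknot to the once-stabilized $\Lambda$ [B, Theorem 1.4].
- Non-decomposable cobordisms with nonempty negative end appear in [L, DRG, P1, P2].
- Casals [Ca] proved that a regular concordance of Cornwell–Ng–Sivek [CNS], from the trefoil to a Whitehead double of $m(9_{46})$, is not decomposable. He also predicts non-decomposable fillings of that double and of the 2-copy of $m(9_{46})$, referring to forthcoming work of Hughes, Ma, Ng and Pan. Those two links are not Lagrangian slice, and both have decomposable fillings [Ca, §3.6].

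**New results.**

**Theorem A.** *There is an explicit Legendrian knot $K$ that bounds a regular Lagrangian disk and has no decomposable filling. The same holds for $K\#\Sigma$ whenever $\Sigma$ is regularly slice. In particular, there are examples in infinitely many smooth knot types.*

So the statements in Problems 1.5 and 1.6 of [B] are false, and the stabilization in Breen's theorem is necessary.

A *round* is a set of saddles performed in disjoint discs of one front. Equivalently, it is a simultaneous surgery along disjoint Legendrian arcs. Breen calls a disk *strongly decomposable* if its surgeries commute, so that one round suffices. He leaves open whether decomposably slice knots are strongly decomposably slice [B, §2].

**Theorem B.** *For each $n\ge1$ there is an explicit decomposably slice knot $K_n$ all of whose decomposable fillings need at least $n$ rounds. In particular, $K_2$ is not strongly decomposably slice.*

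These are statements about Legendrian isotopy classes. We do not decide whether the smooth knot type of $K$ has another representative that is decomposably slice.

**Method.** We use two ideas from [Ca]. First, the image of a saddle in the moduli of sheaves is cut out by a function whose value is forced to be $1$. Second, on a 2-copy, the cone of the continuation map forgets which sheaf it came from.

For a disk the image is a single point, and we do not try to show that it fails to be closed. We use instead pairs of homotopic rank-three representations of the Chekanov–Eliashberg algebra with different composition factors, which we call *exchanges*. No pinch separates two factors that are exchanged. Moreover, an exchange survives a pinch whenever all its factors do. Our knot $K$ has exactly four augmentation classes, all connected by exchanges. So no sequence of pinches isolates one of them.

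## 2. The knots

### 2.1 Notation

We write fronts as words read from left to right, with strands numbered from the top. The letters $l_k$, $r_k$, $\sigma_k$ denote a left cusp, a right cusp and a crossing in positions $k,k+1$. Legendrian isotopy is denoted $\sim$. We use the Reidemeister moves

$$l_k\sigma_{k+1}r_k\sim1\sim l_{k+1}\sigma_kr_{k+1},\tag{R1}$$

$$l_k\sigma_{k+1}\sigma_k\sim l_{k+1},\quad l_{k+1}\sigma_k\sigma_{k+1}\sim l_k,\quad \sigma_k\sigma_{k+1}r_k\sim r_{k+1},\quad \sigma_{k+1}\sigma_kr_{k+1}\sim r_k.\tag{R2}$$

The *$n$-copy* $v^{(n)}$ of a front $v$ consists of $n$ close vertical translates of $v$. For example, $l_1^{(2)}=l_1l_3\sigma_2$ and $r_1^{(2)}=\sigma_2r_3r_1$. A *bundle* is a set of consecutive parallel strands treated as one thick strand. An *eye* is the region of a diagram running from a left cusp to a right cusp. A *potential* $\mu$ assigns integers to strands, with the upper strand at each cusp one higher than the lower.

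### 2.2 The companion arc

Consider the tangle $w=w_1w_2$ with two left endpoints, where

$$w_1=l_1l_1\sigma_2,\qquad w_2=\sigma_4\sigma_3^2\sigma_4\,\sigma_2\sigma_3^2\sigma_2\,\sigma_4\,r_1^3 .$$

Between $w_1$ and $w_2$ its strands have potentials $(3,2,2,1,1,0)$. We call the top two strands there the *band*. Put $\Lambda_0=l_1w$. This is a front of $m(9_{46})$, although we do not use that fact.

**Lemma 1.** *Pinch the band and mark the two new cusps with stars. Relative to its endpoints, $w_1r_1^*l_1^*w_2$ is isotopic to the split union of the unknot $l_1^*r_1$ and the arc $l_1(l_1\sigma_2r_1^*)\sigma_2r_1r_1$. The isotopy moves small neighbourhoods of the starred cusps by translations. The arc is isotopic to $r_1$.*

*Proof.* The tangle is $l_1(l_1\sigma_2r_1^*)\,l_1^*w_2$. The bracket is a small kink next to the first cusp. Carry it along with that cusp, and write $\dot l$ for the decorated cusp. A planar isotopy gives

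$$l_1^*\,\dot l_3\,(\sigma_4\sigma_3)(\sigma_3\sigma_4)(\sigma_2\sigma_3)(\sigma_3\sigma_2)\,\sigma_4r_1^3 .$$

Four (R2) moves absorb the four brackets, changing $\dot l_3$ to $\dot l_4,\dot l_3,\dot l_2,\dot l_3$ in turn. The result $l_1^*\dot l_3\sigma_4r_1^3$ is the stated split union. Two (R1) moves turn the arc into $r_1$. ∎

### 2.3 Definition of $K$ and $K_n$

Let

$$P=(l_1\sigma_2)^6\,r_3^4\,\sigma_2\sigma_1\sigma_3 .$$

Two (R2) moves and six (R1) moves give

$$P\,r_1^{(2)}\sim 1.\tag{2.1}$$

A *block* is the word $Q=P\circ w_1^{(2)}\bullet w_2^{(2)}$. The symbols $\circ$ and $\bullet$ only mark positions, called the *weave site* and the *band site*. Put $K_n'=l_1Q^nr_1$, and give its first cusp the potentials $(0,-1)$.

At a weave site, call the top four strands $1^+,2^+,1^-,2^-$. Their potentials are $(1,6,0,5)$. The strands $i^\pm$ are the ends of the $i$-th copy of $w$. Copy 1 has potentials in $[0,3]$ and copy 2 has potentials in $[5,8]$. At a band site the top four strands have potentials $(3,8,2,7)$.

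To *thread* a band site through a weave site, do the following.

1. At the band site, treat the top four strands as a bundle. Insert on it the 4-copy of $l_1^7\sigma_2\sigma_4\cdots\sigma_{14}r_1^7$. This is a tower of seven thick eyes, made by seven (R1) moves.
2. Stretch the top thick eye horizontally, above everything else, until it passes over the weave site. Call its upper and lower bundles $m^+$ and $m^-$. The potentials of $m^-$ are $(9,14,8,13)$.
3. At the weave site the top six thick or thin strands are now $m^+,m^-,1^+,2^+,1^-,2^-$. Insert on them the braid
$$W=\sigma_2(\sigma_3\sigma_4\sigma_4\sigma_3)^2\sigma_2 .$$
Thus $m^-$ crosses $1^+$, passes down and up across the pair $2^+,1^-$ twice, and crosses $1^+$ again.

Steps 1 and 2 are isotopies. The whole operation reroutes the four strands at the band site along the 4-copy of a single Legendrian arc $\alpha$.

**Definition.** The knot $K$ is obtained from $K_1'$ by threading its band site through its own weave site. The knot $K_n$ is obtained from $K_n'$ by threading the band site of block $j$ through the weave site of block $j+1$, for $1\le j<n$.

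### 2.4 The disks

We use the standard cancellation move for Weinstein diagrams ([G], [DG], [CM, §2]), in the following form.

> Suppose a link $\Lambda$ contains the $n$-copy of a Legendrian arc $\alpha$. Delete this $n$-copy, attach a 1-handle with feet at the ends of $\alpha$, and run $n$ parallel strands over the handle. This gives a link $\widehat\Lambda\subset\partial(S^1\times B^3)$. Let $\Gamma$ be $\alpha$, closed up by one more strand over the handle. A Weinstein 2-handle along $\Gamma$ cancels the 1-handle, and the cancellation turns $\widehat\Lambda$ into $\Lambda$.

In the cancellation, the $n$ strands slide over $\Gamma$ and become Reeb push-offs of $\alpha$. The move takes place in a standard neighbourhood of $\alpha$, so it is valid however $\alpha$ is embedded.

**Proposition 2.** *$K$ bounds a regular Lagrangian disk.*

*Proof.* Apply this construction to the threading arc $\alpha$. Deleting its 4-copy removes the tower and the braid $W$. Hence $\widehat K=l_1P\,\widehat w^{(2)}r_1$, where $\widehat w$ is $w$ with its band running over the 1-handle. In other words, $\widehat w$ is $w_1r_1^*l_1^*w_2$ with the tips of the starred cusps replaced by the feet of the handle.

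Perform the isotopy of Lemma 1, carrying the feet along. The two strands leaving the foot $l_1^*$ now simply close up in a right cusp. Pull this cusp through the handle, which is one of Gompf's isotopy moves [G]. It replaces the foot $r_1^*$ by an ordinary cusp, so $\widehat w\sim r_1$ relative to its endpoints. Taking 2-copies and using (2.1), we see that $\widehat K$ is isotopic to a standard unknot in the boundary of the 0-handle.

Thus $\widehat K$ bounds a standard Lagrangian disk in $S^1\times B^3$. Attaching the 2-handle along $\Gamma$, which is disjoint from $\widehat K$, gives the standard Weinstein ball up to homotopy and turns $\widehat K$ into $K$. A disk obtained in this way is regular [CET, Theorem 1.10]; see also [B, Corollary 1.10]. ∎

**Proposition 3.** *$K_n$ bounds a decomposable disk with $2n$ saddles.*

*Proof.* Put $K_0=U$. We show that two pinches turn $K_n$ into $K_{n-1}\sqcup U\sqcup U$.

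The first block has an empty weave site. It therefore ends with $\sigma_1\sigma_3\,\widetilde w^{(2)}$, where $\widetilde w$ is $w$ with its band rerouted along $\alpha$ (and $\widetilde w=w$ if $n=1$). Both $\sigma_1$ and $\sigma_3$ are crossings between the two parallel copies of $\widetilde w$. They can slide anywhere along $\widetilde w$ inside a standard neighbourhood of that arc.

Slide both onto the doubled lower strand of the band, at the start of $\alpha$, where they read $\sigma_3\sigma_3$. Between them, pinch the middle two strands and then the outer two. By (R2) the result is

$$\sigma_3\,r_2r_1\,l_1l_2\,\sigma_3\ \sim\ \sigma_3^2\,(r_1l_1)^{(2)}\,\sigma_3^2 .$$

This is the 2-copy of the pinched arc, with two extra crossings on each of its two components. The cut band retracts along $\alpha$, which empties the weave site of block 2.

Now apply Lemma 1. The arc component gives back $Pr_1^{(2)}\sim1$. The closed component gives $l_1^{(2)}\sigma_3^2r_1^{(2)}\sim l_1l_2r_2r_1$, which is a split $U\sqcup U$.

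By induction, $2n$ pinches give $2n+1$ split unknots. The resulting filling is connected and has Euler characteristic $1$, so it is a disk. ∎

## 3. The algebra of a front

All DGAs are unital and $\mathbb Z$-graded over $\mathbb F=\mathbb F_2$, with differential of degree $-1$. All fronts carry potentials.

### 3.1 Complexes

Let $B$ be a DGA, and consider a vertical slice of a front with potentials $\mu_1,\mu_2,\dots$. A *complex* on the slice is a strictly upper triangular matrix $A$ over $B$ with $|A_{ij}|=\mu_i-\mu_j-1$ and $\partial A=A^2$. Invertible matrices act by

$$g\cdot A=(gA+\partial g)g^{-1}.$$

A *gauge* is an upper unitriangular $g$ with $|g_{ij}|=\mu_i-\mu_j$. Gauges preserve complexes. Write $E_{ij}$ for the matrix units and put $J=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

At a crossing $\sigma_k$, let $\Pi$ swap the indices $k$ and $k+1$, and put $E=E_{k,k+1}$. If $\partial c=A_{k,k+1}$, then

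$$X_c(A)=\Pi\big((1+cE)\cdot A\big)\Pi$$

is a complex on the next slice. Concretely, one conjugates by $1+cE$, sets the $(k,k+1)$ entry to zero, and swaps the two indices.

**Lemma 4.** *Let $A'=g\cdot A$ for a gauge $g$. Then $A'_{k,k+1}=A_{k,k+1}+\partial g_{k,k+1}$. If $\partial c=A_{k,k+1}$ and $c'=c+g_{k,k+1}$, then $X_{c'}(A')=g'\cdot X_c(A)$ for the gauge $g'=\Pi(1+c'E)\,g\,(1+cE)\Pi$.*

*Proof.* Both identities are immediate. The product $(1+c'E)g(1+cE)$ is unitriangular with zero $(k,k+1)$ entry, so $g'$ is unitriangular. ∎

### 3.2 The Chekanov–Eliashberg algebra

*Straighten* a front by using (R2) to pull each right cusp down below the remaining strands and then to the far right. Every original slice is the top part of a slice of the straightened front.

The Chekanov–Eliashberg DGA $\mathcal A(\Lambda)$ is freely generated by the crossings and right cusps of the straightened front. A crossing $\sigma_k$ has degree $\mu_k-\mu_{k+1}$, read on its left. A right cusp has degree $1$.

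Ng's disk count [N], organized by slices as in [S], takes the following form. Define complexes $\mathbf A$ over $\mathcal A(\Lambda)$ from left to right.

- At a left cusp, insert a direct summand $J$.
- At a crossing $c=\sigma_k$, put $\partial c=\mathbf A_{k,k+1}$ and pass to $X_c(\mathbf A)$.
- For a right cusp $c$ in positions $k,k+1$ of the last slice, put $\partial c=1+\mathbf A_{k,k+1}$.

An isotopy of links with potential preserves $\mathcal A(\Lambda)$ up to isomorphism and stabilization [Che, N]. A stabilization adds free generators $a,a'$ with $\partial a=a'$. The DGA of a split union is the free product.

### 3.3 Sequences

The next notion is a version, with DGA coefficients, of the Morse complex sequences of Pushkar and Henry [H]. A *sequence over $B$* carries a complex across a front from left to right by these moves:

- apply a gauge;
- pass a crossing $\sigma_k$ by swapping indices, provided $A_{k,k+1}=0$;
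- insert a direct summand $J$ at a left cusp, or delete one at a right cusp.

**Lemma 5.** *A sequence over $B$ on a link $\Lambda$ gives a DGA map $f:\mathcal A(\Lambda)\to B$. On each original slice, $f(\mathbf A)$ is gauge equivalent to the complex of the sequence.*

*Proof.* Extend the sequence to the straightened front by carrying each deleted summand along. Define $f$ from left to right, maintaining a gauge $g$ with $f(\mathbf A)=g\cdot A$. At a gauge move, update $g$. At a left cusp, extend $g$ by the identity. At a crossing or right cusp $c$ in positions $k,k+1$, put $f(c)=g_{k,k+1}$. Lemma 4 gives $\partial f(c)=f(\partial c)$ and, at a crossing, supplies the next gauge. ∎

For an $n\times n$ complex $Y$, put

$$\operatorname{Cone}(Y)=\begin{pmatrix}Y&1\\0&Y\end{pmatrix},\qquad g_Y=\begin{pmatrix}1&0\\Y&1\end{pmatrix}.$$

Since $\partial Y=Y^2$, we have

$$g_Y\cdot\operatorname{Cone}(0)=\operatorname{Cone}(Y).\tag{3.1}$$

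**Lemma 6.** *The following moves on bundles can be realized by sequences.*

*(a) Two adjacent bundles may cross if the block between them is zero.*

*(b) At the $n$-copy of a cusp, a direct summand $\operatorname{Cone}(Y)$ may be inserted or deleted.*

*(c) Let $a,b,c$ be consecutive bundles, with $b$ and $c$ having equal potentials. Suppose $a,b$ carry a direct summand $\operatorname{Cone}(Y)$ of $A$, and $A_{cc}=Y$. Then one can pass a crossing of $b$ with $c$ with the same matrix $A$ on both sides.*

*Proof.* Part (a) is clear.

(b) The $n$-copy of a left cusp first creates strands in the order $1^+,1^-,\dots,n^+,n^-$, carrying $\operatorname{Cone}(0)$. In this order $g_Y$ is a gauge, because its off-diagonal entries are in positions $(i^-,j^+)$ with $i<j$. Apply it. The crossings that follow interchange $i^-$ and $j^+$ for $i<j$, and those entries of $\operatorname{Cone}(Y)$ vanish. For a right cusp, reverse these steps.

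(c) Apply the gauge $1+E_{bc}$. The $(b,c)$ block becomes $Y+Y=0$, so the bundles may cross. Then apply $1+E_{bc}$ again, with indices referring to positions. The total effect is the action of

$$(1+E_{bc})\Pi(1+E_{bc})=1+E_{cb}.$$

Put $Z=AE_{ca}+E_{ca}A$. Then $\partial Z=AZ+ZA$. Also $Z=E_{cb}+V$, where $V=\sum_{i<a}A_{ic}E_{ia}$ is strictly upper triangular. Hence $1+Z=(1+V)(1+E_{cb})$, and this matrix fixes $A$. A final gauge $1+V$ therefore restores $A$. ∎

## 4. The obstruction

For $d=(d_1,\dots,d_m)\in\mathbb Z^m$, let $\mathcal P_d$ consist of the triples $(X,X',H)$ of $m\times m$ matrices over $\mathbb F$ with $X$ and $X'$ upper triangular. It is a DGA with

$$(X,X',H)(Y,Y',G)=(XY,\ X'Y',\ XG+HY'),\qquad \partial(X,X',H)=(0,0,X+X').$$

Here $E_{ij}$ has degree $d_i-d_j$ in the first two slots and degree $d_i-d_j-1$ in the third. The diagonal entries $\chi_i=X_{ii}$ and $\chi_i'=X'_{ii}$ are DGA maps $\mathcal P_d\to\mathbb F$.

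An *augmentation* is a DGA map $\mathcal A(\Lambda)\to\mathbb F$. A *homotopy* from $\epsilon$ to $\epsilon'$ is a DGA map $(\epsilon,\epsilon',\eta):\mathcal A(\Lambda)\to\mathcal P_{(0)}$. Equivalently, $\eta$ is an $(\epsilon,\epsilon')$-derivation with $\epsilon+\epsilon'=\eta\partial$. Let $\mathrm{Cl}(\Lambda)$ be the set of augmentations modulo the equivalence relation generated by homotopy.

Put $\mathcal P=\mathcal P_{(0,9,6)}$. Its grading gives the following property:

$$\mathcal P\text{ vanishes in degree }1,\text{ and its degree-}0\text{ cycles are the }(X,X,0)\text{ with }X\text{ diagonal.}\tag{4.1}$$

**Definition.** An *exchange* is a DGA map $f:\mathcal A(\Lambda)\to\mathcal P$. It *joins* the class $[\chi_if]$ to the class $[\chi_i'f]$ for $i=1,2,3$. It is *supported in* $S\subset\mathrm{Cl}(\Lambda)$ if all six classes lie in $S$.

For a class $\epsilon$, put $S_0(\epsilon)=\mathrm{Cl}(\Lambda)$. Let $S_{r+1}(\epsilon)$ consist of $\epsilon$ and the classes connected to it by chains of exchanges supported in $S_r(\epsilon)$. Define

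$$\operatorname{depth}(\Lambda)=\min\{r:\ S_r(\epsilon)=\{\epsilon\}\text{ for some }\epsilon\}\in\mathbb N\cup\{\infty\}.$$

Depth is an isotopy invariant. Indeed, the inclusion and the projection of a stabilization induce mutually inverse bijections on classes, and both pull exchanges back to exchanges.

Call a decomposable filling *graded* if its intermediate links carry potentials compatible with all its moves. At a saddle, this means that the two facing cusps have the same potentials.

Every decomposable disk is graded. It has one more birth than saddles, so by connectedness each saddle merges two components of the surface built so far. Adding a constant to the potentials on one of those components makes the cusps match.

**Lemma 7.** *(a) Suppose a front $D$ contains $l_k\sigma_{k+1}$, and this crossing $u$ has degree $0$. Let $D_-$ be $D$ with the letter $u$ deleted. Then $\partial u=0$, and there is an isomorphism $\mathcal A(D)/(u+1)\cong\mathcal A(D_-)$ fixing the generators to the left of $u$.*

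*(b) If $\Lambda_+$ is obtained from $\Lambda_-$ by a round of graded saddles, then for suitable fronts*

$$\mathcal A(\Lambda_-)\cong\mathcal A(\Lambda_+)/(u_1+1,\dots,u_m+1),$$

*where the $u_i$ are cycles of degree $0$.*

*(c) In both cases the classes of the quotient are identified with the classes taking the value $1$ on the cycles $u$ or $u_i$.*

*Proof.* (a) The new cusp carries a direct summand, so $\partial u=0$. Define $\pi:\mathcal A(D)\to\mathcal A(D_-)$ to be the identity to the left of $u$, and put $\pi(u)=1$. The proof of Lemma 6(c), with $Y=0$, shows that just after $u$ we have $\pi(\mathbf A)=g\cdot\mathbf A_-$. Here $g$ is a gauge involving only earlier generators.

At each later generator $c$, in positions $j,j+1$, put $\pi(c)=c+g_{j,j+1}$, and at crossings update $g$ by Lemma 4. That lemma shows that $\pi$ is a DGA map. It is a triangular change of the generators other than $u$, so it induces the isomorphism.

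(b) At each pinch site of $\Lambda_+$, on strands $k,k+1$, insert

$$l_{k+1}\,\sigma_{k+2}\,\sigma_k\sigma_{k+1}r_{k+2}.$$

This is an isotopy: commute $\sigma_{k+2}$ with $\sigma_k$, apply (R2) to get $l_{k+1}\sigma_kr_{k+1}$, and apply (R1). The crossing $\sigma_{k+2}$ has degree $0$, because $\mu_k=\mu_{k+1}+1$. Deleting it leaves

$$l_{k+1}\sigma_k\sigma_{k+1}r_{k+2}\sim l_kr_{k+2}\sim r_kl_k,$$

which is the pinch. Apply (a) to these crossings from right to left.

(c) Homotopic augmentations agree on cycles. A homotopy between augmentations with value $1$ on a degree-$0$ element sends that element to $(1,1,0)=1$. It therefore descends to the quotient. ∎

**Theorem 8.** *If $\Lambda$ has a graded decomposable filling with $d$ rounds, then $\operatorname{depth}(\Lambda)\le d$.*

*Proof.* The empty link has depth $0$, and isotopies preserve depth. A birth adds a free cycle of degree $1$. Every DGA map to $\mathbb F$, $\mathcal P_{(0)}$ or $\mathcal P$ kills it, so births preserve depth.

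Consider a round from $\Lambda_-$ to $\Lambda_+$. By Lemma 7,

$$\mathrm{Cl}(\Lambda_-)=\{u_1=\dots=u_m=1\}\subset\mathrm{Cl}(\Lambda_+).$$

Let $f$ be an exchange of $\Lambda_+$. By (4.1), $f(u_i)=(X,X,0)$ with $X$ diagonal. This has two consequences.

1. Classes joined by $f$ agree on every $u_i$.
2. If $f$ is supported in $\mathrm{Cl}(\Lambda_-)$, then every $f(u_i)=1$, so $f$ is an exchange of $\Lambda_-$.

Fix $\epsilon\in\mathrm{Cl}(\Lambda_-)$, and write $S_r^\pm$ for the sets $S_r(\epsilon)$ computed for $\Lambda_\pm$. The first point gives $S_1^+\subset S_0^-$. The second then gives $S_{r+1}^+\subset S_r^-$ for all $r$, by induction. Hence $\operatorname{depth}(\Lambda_+)\le\operatorname{depth}(\Lambda_-)+1$. ∎

## 5. Counting augmentation classes

**Lemma 9.** *Inserting a clasp $\sigma_k^2$ at a slice with $|\mu_k-\mu_{k+1}|\ge2$ does not change $|\mathrm{Cl}|$.*

*Proof.* Put $\delta=\mu_k-\mu_{k+1}$. The two new generators have degrees $\pm\delta$. Their differentials are $\mathbf A_{k,k+1}$, of degree $\delta-1$, and $0$.

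The algebras $\mathbb F$ and $\mathcal P_{(0)}$ live in degrees $0$ and $-1$. So a graded algebra map to either one kills the new generators and $\mathbf A_{k,k+1}$. Under such a map the clasp acts on $\mathbf A$ by swapping two indices twice, so the equations for the other generators are unchanged. Thus augmentations and homotopies of the two fronts correspond bijectively. ∎

**Lemma 10.** *For knots $\Lambda_1,\Lambda_2$ with potentials, there is a DGA map $\mathcal A(\Lambda_1\#\Lambda_2)\to\mathcal A(\Lambda_1)*\mathcal A(\Lambda_2)$ inducing a bijection $\mathrm{Cl}(\Lambda_1)\times\mathrm{Cl}(\Lambda_2)\to\mathrm{Cl}(\Lambda_1\#\Lambda_2)$.*

*Proof.* Connected sum is well defined on oriented isotopy classes [EH], so we may use the following front. Stack a plat of $\Lambda_1$ above a plat of $\Lambda_2$, and join them by one crossing $u$ just after the left cusps. A preliminary (R1) move arranges either relative orientation.

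By Lemma 7, it suffices to show that every augmentation has $\epsilon(u)=1$. Just after $u$, the block of $\epsilon(\mathbf A)$ on the upper plat is $J\oplus\dots\oplus J\oplus\epsilon(u)J$. Afterwards this block changes only by conjugation. At the right end all its entries $(2i-1,2i)$ equal $1$, so its rank is half its size. Hence $\epsilon(u)=1$. ∎

**Lemma 11.** *$\Lambda_0$ has exactly two classes. They are distinguished by the value of $\mathbf A_{12}$ at the band.*

*Proof.* Name the ten crossings, in order, $b_1,c_1,y_1,z_1,c_2,b_2,y_2,z_2,b_3,c_3$. Then $|b_i|=|c_i|=0$, $|y_i|=1$ and $|z_i|=-1$. At the band, $\mathbf A_{12}=b_1$. The recursion of §3.2 shows that $b_1,c_1,z_1,z_2$ are cycles and that

$$\partial c_2=z_1b_1,\qquad\partial b_2=c_1z_1,\qquad\partial b_3=b_1z_2,\qquad\partial c_3=z_2c_1,$$

$$\partial y_1=b_1c_1,\qquad\partial y_2=1+b_2b_1+c_1c_2 .$$

Modulo words containing some $y_i$ or $z_i$, the three right cusps have differentials

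$$1+b_1+b_3+b_1b_2b_3,\qquad1+b_3c_1+b_1c_3,\qquad1+c_1+c_3+c_3c_2c_1 .$$

So the augmentations form two families:

- $b_1=b_2=c_3=1$ and $c_1=0$, with $c_2,b_3$ free;
- $c_1=c_2=b_3=1$ and $b_1=0$, with $b_2,c_3$ free.

The cycle $b_1$ separates the families. Given $\epsilon$ and any values $\eta(z_1),\eta(z_2)$, the rule $\epsilon'(c)=\epsilon(c)+\eta(\partial c)$ defines a homotopic augmentation, generator by generator from left to right. By the displayed formulas, this changes the two free values arbitrarily. ∎

From now on, $\Lambda$ denotes either $K_n$ or $K$, with $n=1$ in the latter case.

**Proposition 12.** $|\mathrm{Cl}(\Lambda)|=4^n$.

*Proof.* Each braid $W$ can be removed by successively deleting clasps between a strand of $m^-$ and one of $1^+,2^+,1^-$. The former have potential at least $8$ and the latter at most $6$. By Lemma 9, $|\mathrm{Cl}(\Lambda)|=|\mathrm{Cl}(K_n')|$.

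In each block of $K_n'$, the tangle $\sigma_2\sigma_1\sigma_3w^{(2)}$ consists of two arcs, each a copy of $w$. Copy 2 starts above copy 1. Keeping its endpoints fixed, raise copy 2 until it lies entirely above copy 1. After a generic perturbation, this motion is an isotopy except at finitely many tangencies between the two fronts. Each tangency inserts or deletes a clasp between potentials in $[0,3]$ and $[5,8]$, so Lemma 9 applies.

The result is a front of $U$ with $2n$ right cusps replaced by $w$. This is a connected sum of $2n$ copies of $\Lambda_0$, with some orientations. Lemmas 10 and 11 give $2^{2n}$ classes. ∎

We now define coordinates on the classes. Let $(a_{kl})$ be the $4\times4$ block of $\mathbf A$ on the doubled band of block $j$, just after $w_1^{(2)}$. The potentials there are $(3,8,2,7)$, so $a_{13}$ and $a_{24}$ have degree $0$. Put

$$\mathsf s_j(\epsilon)=\epsilon(a_{13}),\qquad\mathsf t_j(\epsilon)=\epsilon(a_{24}).$$

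We have $\partial a_{13}=a_{12}a_{23}$ and $\partial a_{24}=a_{23}a_{34}$. These factors have degree $-6$ or $5$, so every homotopy kills them. Hence $\mathsf s_j$ and $\mathsf t_j$ depend only on the class of $\epsilon$.

## 6. Constructing exchanges

**Proposition 13.** *Let $B$ be a DGA. For each block $j$, choose $p_j,q_j,h_j,s_j,t_j\in B$ of degrees $-9,3,5,0,0$, and put $x_j=p_jq_j$. Assume that*

$$\partial p_j=\partial q_j=\partial h_j=0,\qquad\partial s_j=x_jh_j,\qquad\partial t_j=h_jx_j,\tag{6.1}$$

$$s_j^2=s_j,\qquad t_j^2=t_j,\qquad h_js_j+t_jh_j=h_j,\qquad s_jx_j=x_jt_j.\tag{6.2}$$

*Assume also that $p_j=0$ if weave site $j$ is empty, and that*

$$p_js_i=p_jx_i=0\quad\text{if band site }i\text{ is threaded through weave site }j.\tag{6.3}$$

*Then there is a DGA map $f:\mathcal A(\Lambda)\to B$ such that, for every DGA map $\chi:B\to\mathbb F$,*

$$\mathsf s_j(\chi f)=\chi(s_j),\qquad\mathsf t_j(\chi f)=\chi(t_j).$$

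*Proof.* Put

$$Y_j=\begin{pmatrix}0&x_j\\0&0\end{pmatrix},\qquad e_j=\begin{pmatrix}s_j&0\\h_j&t_j\end{pmatrix},\qquad C_j=\begin{pmatrix}Y_j&e_j\\0&Y_j\end{pmatrix}.$$

By (6.1) and (6.2),

$$\partial Y_j=Y_j^2=0,\qquad e_j^2=e_j,\qquad\partial e_j=Y_je_j+e_jY_j.\tag{6.4}$$

We construct a sequence over $B$. The two long strands beneath the blocks carry a summand $J$. Each thick eye in the tower at band site $i$ carries a summand $\operatorname{Cone}(C_i)$, inserted and deleted by Lemma 6(b). Summands not mentioned in a step are carried along unchanged.

*Step 1: the word $P$.* By Lemma 6(c), the word $(l_1\sigma_2)^6$ creates six summands $J$. Four are deleted at $r_3^4$. The crossings $\sigma_2\sigma_1\sigma_3$ involve different summands, so they are allowed. We reach the weave site with a summand $\operatorname{Cone}(0)$ on $1^+,2^+,1^-,2^-$.

*Step 2: the braid $W$ changes $\operatorname{Cone}(0)$ to $\operatorname{Cone}(Y_j)$.* If site $j$ is empty, then $Y_j=0$ and there is nothing to do. Otherwise let band site $i$ be threaded through it. Put

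$$\mathbf p=(p_j,0,0,0),\qquad\mathbf q=(q_j,0,0,0)^T .$$

The first column of $C_i$ is zero and its first row is $(0,x_i,s_i,0)$. So $C_i\mathbf q=0$, and $\mathbf pC_i=0$ by (6.3).

First $m^-$ crosses $1^+$, which lies in a different summand. Now $m^-,2^+,1^-$ are consecutive, and the principal block on them is $C_i\oplus0\oplus0$. Index matrices by the names of the strands. Let $M$ have the single block $\mathbf p$ in position $(1^-,m^-)$, and let $N$ have the single block $\mathbf q$ in position $(m^-,2^+)$.

Both $1+M$ and $1+N$ fix the principal block. The matrix $1+N$ is a gauge when $m^-$ is above the pair $2^+,1^-$. The matrix $1+M$ is a gauge when $m^-$ is below the pair. Perform the following twice: apply $1+N$, cross down, apply $1+M$, cross up. All these crossings are allowed, because the principal block never changes.

Since $M^2=N^2=NM=0$, the total effect is the action of

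$$\big((1+M)(1+N)\big)^2=1+MN=1+x_jE_{1^-,2^+}.$$

This is $g_{Y_j}$ on the four thin strands and the identity elsewhere. By (3.1), the thin strands now carry $\operatorname{Cone}(Y_j)$, and the thick eye is again a direct summand $\operatorname{Cone}(C_i)$. So $m^-$ may cross back over $1^+$.

*Step 3: the 2-copy of $w$.* This step uses the familiar relation between satellites and representations; compare [NR].

An augmentation $\epsilon$ of $\Lambda_0$ gives a sequence over $\mathbb F$ with complexes $A=\epsilon(\mathbf A)$. At the right end, replacing each basis vector $v_{2k-1}$ by $Av_{2k}$ is a gauge taking $A$ to $J\oplus J\oplus J$, so the sequence closes up.

Choose one augmentation from each class in Lemma 11. Together they give a sequence on $w$ over $\mathbb F\times\mathbb F=\mathbb F[e]/(e^2+e)$. It starts with $J$ and has $A_{12}=e$ at the band.

For a matrix $Z$ over this ring, let $\widetilde Z$ be the block matrix obtained by substituting $1\mapsto I_2$ and $e\mapsto e_j$. Let $\mathbf Y=\operatorname{diag}(Y_j,\dots,Y_j)$. By (6.4), the substitution is multiplicative and $\partial\widetilde Z=\mathbf Y\widetilde Z+\widetilde Z\mathbf Y$. It follows that $\mathbf Y+\widetilde A$ is a complex, and that

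$$\widetilde g\cdot(\mathbf Y+\widetilde A)=\mathbf Y+\widetilde{gAg^{-1}} .$$

Zero off-diagonal entries become zero blocks, and summands $J$ become summands $\operatorname{Cone}(Y_j)$. By Lemma 6(a) and (b), we obtain a sequence on $w^{(2)}$. It starts with $\operatorname{Cone}(Y_j)$, and its block on the doubled band is $C_j$.

*Step 4: the tower.* The bundle at band site $j$ has diagonal block $C_j$, and each thick eye above it carries a summand $\operatorname{Cone}(C_j)$. By Lemma 6(c), all seven thick crossings can be passed without changing the matrix.

This completes the sequence, and Lemma 5 gives $f$. The four potentials on the doubled band are distinct, so $\chi$ sends any gauge on those strands to the identity. The block of $\chi f(\mathbf A)$ there is therefore $\chi(C_j)$. Its $(1,3)$ and $(2,4)$ entries are $\chi(s_j)$ and $\chi(t_j)$. ∎

**Corollary 14.** *The coordinates $(\mathsf s_j,\mathsf t_j)_j$ give a bijection $\mathrm{Cl}(\Lambda)\to(\mathbb F^2)^n$.*

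*Proof.* Apply Proposition 13 with $B=\mathbb F$, with $p_j=q_j=h_j=0$, and with arbitrary $s_j,t_j$. This proves surjectivity. Both sets have $4^n$ elements by Proposition 12. ∎

**Proposition 15.** *Suppose band site $i$ is threaded through weave site $j$. Let $v^1,v^2,v^3$ be classes with*

$$\mathsf s_j(v^1)=\mathsf s_i(v^2)=\mathsf t_j(v^3)=0 .$$

*Let $\bar v^1$ be $v^1$ with $\mathsf s_j$ changed to $1$, let $\bar v^2=v^2$, and let $\bar v^3$ be $v^3$ with $\mathsf t_j$ changed to $1$. Then there is an exchange $f$ with $[\chi_kf]=v^k$ and $[\chi_k'f]=\bar v^k$ for $k=1,2,3$.*

*Proof.* Take $B=\mathcal P$. For each block $m$, put

$$s_m=\big(\operatorname{diag}(\mathsf s_m(v^k))_k,\ \operatorname{diag}(\mathsf s_m(\bar v^k))_k,\ 0\big),$$

and define $t_m$ in the same way from $\mathsf t_m$.

For $m\ne j$, put $p_m=q_m=h_m=0$. Then $s_m$ and $t_m$ are closed idempotents, so (6.1) and (6.2) hold. For $m=j$, put

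$$p_j=(E_{12},E_{12},0),\qquad q_j=(E_{23},E_{23},0),\qquad h_j=(0,0,E_{31}).$$

These are cycles of degrees $-9,3,5$, and $x_j=(E_{13},E_{13},0)$. The elements $s_j,t_j$ are idempotent, and direct multiplication gives

$$\partial s_j=(0,0,E_{11})=x_jh_j,\qquad\partial t_j=(0,0,E_{33})=h_jx_j,$$

$$h_js_j=h_j,\qquad t_jh_j=0,\qquad s_jx_j=(0,E_{13},0)=x_jt_j .$$

Finally, $p_js_i=0$ because $\mathsf s_i(v^2)=0$, and $p_jx_i=0$ because $E_{12}E_{13}=0$. Proposition 13 gives $f$, and Corollary 14 identifies its six classes. ∎

## 7. Proofs of the theorems

A genus-$g$ filling of a knot satisfies $tb=2g-1$ [Cha]. So every decomposable filling of a Lagrangian slice knot is a disk. It is therefore graded, and Theorem 8 applies to it.

**Proof of Theorem A.** The knot $K$ is regularly slice by Proposition 2. By Corollary 14, its classes are the four pairs $(\mathsf s,\mathsf t)\in\mathbb F^2$. For $\nu=0,1$, apply Proposition 15 with $i=j=1$ and

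$$v^1=(0,\nu),\qquad v^2=(0,0),\qquad v^3=(\nu,0).$$

The two resulting exchanges join $(0,\nu)$ to $(1,\nu)$ and $(\nu,0)$ to $(\nu,1)$. They connect all four classes. By induction, $S_r(\epsilon)=\mathrm{Cl}(K)$ for every $r$ and every $\epsilon$. Hence $\operatorname{depth}(K)=\infty$, and by Theorem 8 the knot $K$ has no decomposable filling.

Now let $\Sigma$ be regularly slice. The boundary connected sum of the two regular disks is a regular disk for $K\#\Sigma$. By Lemma 10, the classes of $K\#\Sigma$ are the pairs $(\epsilon,\epsilon_\Sigma)$. An exchange of $K$ and an augmentation of $\Sigma$ together define a map from the free product to $\mathcal P$, and hence an exchange of $K\#\Sigma$. Therefore

$$S_r(\epsilon,\epsilon_\Sigma)\supset\mathrm{Cl}(K)\times\{\epsilon_\Sigma\}\quad\text{for all }r,$$

and $K\#\Sigma$ also has infinite depth.

Finally, $K$ is smoothly knotted, because an unknot with $tb=-1$ is isotopic to $U$ [EF]. So $K,\ K\#K,\ K\#K\#K,\dots$ have distinct smooth types. ∎

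**Proof of Theorem B.** The knot $K_n$ is decomposably slice by Proposition 3. Fix a class $\epsilon$. Let $Z_r$ be the set of classes whose coordinates agree with those of $\epsilon$ in blocks $1,\dots,r$. We claim that $S_r(\epsilon)\supset Z_r$ for $r\le n-1$. This is clear for $r=0$.

Assume the claim for $r$, and let $j\ge r+2$. Band site $j-1$ is threaded through weave site $j$, and the coordinates of both blocks are unconstrained in $Z_r$. So the classes $v^1,v^2,v^3$ of Proposition 15 can all be chosen in $Z_r$. Thus any element of $Z_r$ is joined, by an exchange supported in $Z_r$, to the class obtained by changing its $\mathsf s_j$ or its $\mathsf t_j$. These changes connect $\epsilon$ to every element of $Z_{r+1}$, which proves the claim.

The set $Z_{n-1}$ has four elements, so $\operatorname{depth}(K_n)\ge n$. By Theorem 8, every decomposable filling of $K_n$ needs at least $n$ rounds. ∎

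## References

[B] J. Breen, *Regularly slice implies once-stably decomposably slice*, arXiv:2410.21031.

[BZ] J. Breen and A. Zupan, *Derivative links in contact topology*, arXiv:2609.30182.

[Ca] R. Casals, *Decomposable concordances induce closed immersions*, arXiv:2611.03448.

[CM] R. Casals and E. Murphy, *Legendrian fronts for affine varieties*, Duke Math. J. 168 (2019).

[Cha] B. Chantraine, *Lagrangian concordance of Legendrian knots*, Algebr. Geom. Topol. 10 (2010).

[Che] Yu. Chekanov, *Differential algebra of Legendrian links*, Invent. Math. 150 (2002).

[CET] J. Conway, J. Etnyre and B. Tosun, *Symplectic fillings, contact surgeries, and Lagrangian disks*, Int. Math. Res. Not. (2021).

[CNS] C. Cornwell, L. Ng and S. Sivek, *Obstructions to Lagrangian concordance*, Algebr. Geom. Topol. 16 (2016).

[DRG] G. Dimitroglou Rizell and R. Golovko, *Instability of Legendrian knottedness, and non-regular Lagrangian concordances of knots*, preprint (2024).

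[DG] F. Ding and H. Geiges, *Handle moves in contact surgery diagrams*, J. Topol. 2 (2009).

[EHK] T. Ekholm, K. Honda and T. Kálmán, *Legendrian knots and exact Lagrangian cobordisms*, J. Eur. Math. Soc. 18 (2016).

[EF] Y. Eliashberg and M. Fraser, *Topologically trivial Legendrian knots*, J. Symplectic Geom. 7 (2009).

[EGL] Y. Eliashberg, S. Ganatra and O. Lazarev, *Flexible Lagrangians*, Int. Math. Res. Not. (2020).

[EH] J. Etnyre and K. Honda, *On connected sums and Legendrian knots*, Adv. Math. 179 (2003).

[G] R. Gompf, *Handlebody construction of Stein surfaces*, Ann. of Math. 148 (1998).

[H] M. B. Henry, *Connections between Floer-type invariants and Morse-type invariants of Legendrian knots*, Pacific J. Math. 249 (2011).

[L] F. Lin, *Exact Lagrangian caps of Legendrian knots*, J. Symplectic Geom. 14 (2016).

[N] L. Ng, *Computable Legendrian invariants*, Topology 42 (2003).

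[NR] L. Ng and D. Rutherford, *Satellites of Legendrian knots and representations of the Chekanov–Eliashberg algebra*, Algebr. Geom. Topol. 13 (2013).

[S] S. Sivek, *A bordered Chekanov–Eliashberg algebra*, J. Topol. 4 (2011).

[P1] *Non-decomposable Lagrangian endoconcordances and Khovanov homology*, arXiv:2608.27316.

[P2] *Non-decomposable cobordisms via Lagrangian moves*, arXiv:2609.35048.

[P3] *Nearly Lefschetz fibrations, Stein structures, and regular Lagrangians*, arXiv:2610.08440.
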